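\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}
\newcommand{\cH}{\mathcal{H}}\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cJ}{\mathcal{J}}
\newcommand{\fp}{\mathfrak{p}}\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fr}{\mathfrak{r}}\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fz}{\mathfrak{z}}\newcommand{\fa}{\mathfrak{a}_G}
\newcommand{\bG}{\overline{G}}\newcommand{\Nm}{\mathrm{N}}
\newcommand{\one}{\mathbf{1}}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Pic}{Pic}\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Ad}{Ad}\DeclareMathOperator{\ad}{ad}
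\DeclareMathOperator{\GL}{GL}\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\divi}{div}
\DeclareMathOperator{\rk}{rk}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\title[Integral points on compactifications of linear groups]{Integral points of bounded height on compactifications of linear algebraic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We count integral points of bounded height on every partial bi-equivariant compactification of a connected linear algebraic group over a number field, for every big height. This extends Santens's work on toric varieties and needs no assumption on invertible functions. The leading coefficient is in general an almost periodic function. We prove that it is constant for the log anticanonical height, and that for other heights it can be non-constant already on the affine plane. The proof uses the decay of adelic matrix coefficients.
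\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
Let $G$ be a connected linear algebraic group over a number field $F$. By a \emph{compactification} of $G$ we mean a proper variety $X$ which contains $G$ as a dense open subset and to which both the left and the right action of $G$ extend. If $G$ is a torus and $X$ is normal then $X$ is a toric variety.

Rational points of bounded height on toric varieties were counted by Batyrev and Tschinkel \cite{BT96,BT98}. The problem for integral points on a toric open subset $U\subset X$ was taken up by Chambert-Loir and Tschinkel \cite{CLT10b}, and Wilsch \cite{Wil22} found an obstruction which changes the answer. The main theorem of Santens \cite[Thm.~1.1]{San23} states that the number of integral points of height at most $B$ in the torus is asymptotic to $cB^a(\log B)^b$, provided that $X$ is smooth, the height is big and $\overline F[U]^\times=\overline F^\times$.

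In this paper we replace the torus by an arbitrary connected linear group and drop the assumption on invertible functions. We prove the following.

\begin{theorem}\label{thm:main}
Let $X$ be a compactification of $G$, let $D\subset X\setminus G$ be a closed $G\times G$-stable subset and put $U:=X\setminus D$. Let $H$ be a height attached to a big line bundle $L$ on $X$. Let $\mathcal U$ be an integral model of $U$ with $G(F)\cap\mathcal U(\cO_F)\neq\emptyset$, and put
\[
\cN(B):=\#\{\gamma\in G(F)\cap\mathcal U(\cO_F):H(\gamma)\le B\}.
\]
Let $a\in\Q_{\ge0}$ and $b\in\Z_{\ge 0}$ be given by \eqref{eq:ab}. Then $\cN(B)\asymp B^a(\log B)^b$ for all large $B$. Moreover there is a Stepanov almost periodic function $c:\R\to\R_{>0}$, bounded above and away from zero, such that
\[
\cN(B)\sim c(\log B)\,B^a(\log B)^b
\]
as $B\to\infty$ outside a set of logarithmic density zero.
\end{theorem}

The exceptional set only accounts for jumps of $c$. It is absent if the points are counted with a continuous weight (Theorem \ref{thm:smooth}), and it is absent in the cases where we show that $c$ is constant (Theorem \ref{thm:constant}).

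\subsection{The exponents}\label{sec:exponents}
Call $(X,D)$ \emph{log smooth} if $X$ is smooth and projective, $X\setminus G$ has geometrically simple normal crossings and $D$ is a reduced divisor. In general the exponents are computed on a log smooth resolution, see \S\ref{sec:reductions}.

Let $D_\alpha$, for $\alpha\in\cA$, be the irreducible components of $X\setminus G$, and let $\cA_U$ be the set of $\alpha$ with $D_\alpha\not\subset D$. Let $\omega$ be a non-zero right invariant top form on $G$. As $\Pic G$ is finite we can write
\[
L\sim_\Q\sum_\alpha\lambda_\alpha D_\alpha,\qquad -\divi\omega=\sum_\alpha\kappa_\alpha D_\alpha.
\]
Let $\cB$ be the disjoint union, over $v\mid\infty$, of the sets of irreducible components of $(X\setminus G)_{F_v}$. A component $D_\beta$ inherits $\lambda_\beta$ and $\kappa_\beta$ from the $D_\alpha$ which contains it. A subset $A\subset\cB$ is a \emph{face} if for every $v$ its members at $v$ have a common $F_v$-point. It is a \emph{face of $D$} if moreover they all lie in $D$. These are the faces of the analytic Clemens complex \cite{CLT10a}, except that we do not separate the components of a stratum. On $\R^{\cA_U\sqcup\cB}$ we put
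\begin{gather*}
\lambda(x):=\sum_j\lambda_jx_j,\qquad
\rho(x):=\sum_{\alpha\in\cA_U}\kappa_\alpha x_\alpha+\sum_{\beta\in\cB}(\kappa_\beta-1)x_\beta,\\
C_A:=\Big\{x\in\R_{\ge0}^{\cA_U\sqcup A}:\sum_jx_j\ord_{D_j}(m)=0\text{ for all characters }m:G\to\Gm\text{ over }F\Big\}.
\end{gather*}
The set $\Delta_A:=C_A\cap\{\lambda\le1\}$ is a polytope by Lemma \ref{lem:big}. With $A$ ranging over the faces of $D$, we define
\begin{equation}\label{eq:ab}
a:=\max_A\max_{x\in\Delta_A}\rho(x),\qquad b:=\max_A\dim\big(\Delta_A\cap\{\rho=a\}\big).
\end{equation}
In the setting of \cite{San23}, the cone $C_A$ is dual to the effective cone which Wilsch and Santens attach to the face, and $\lambda$ and $\rho$ are the classes of $L$ and of the log anticanonical divisor. Faces with an analytic obstruction are not discarded in \eqref{eq:ab}.

\subsection{Main results}
The function $c$ is constant in the cases of most interest.

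\begin{theorem}\label{thm:constant}
In the situation of Theorem \ref{thm:main}, assume one of the following.
\begin{enumerate}
\item The pair $(X,D)$ is log smooth and $L=-(K_X+D)$.
\item The group $G$ is a torus and $L$ is nef.
\item The largest torus quotient $T$ of $G$ has a finite group of units $T(\cO_F)$.
\item One has $D(F_v)=\emptyset$ for all $v\mid\infty$.
\item One has $a=0$.
\end{enumerate}
Then there is a constant $c>0$ such that $\cN(B)\sim cB^a(\log B)^b$ as $B\to\infty$.
\end{theorem}

In case (1) we have $a=1$, unless $\cN(B)$ is bounded. Case (3) contains all groups whose radical is unipotent. In Theorem \ref{thm:peyre} we give a formula of Peyre type for $c$ in case (1), under Santens's assumption on invertible functions and a condition on compact quotients of $G$ which is automatic for tori.

One would like $c$ to be constant for every big height. This is false.

\begin{theorem}\label{thm:example}
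Let $F=\Q(\sqrt2)$. There are a smooth projective split toric surface $X$, a toric divisor $D$ with $U=\A^2$ and a big height such that, for the standard model, $\cN(B)\asymp B$ but $\cN(B)/B$ has no limit.
\end{theorem}

This example satisfies the hypotheses of \cite[Thm.~1.1]{San23}, so that statement has to be amended for general big heights. Theorem \ref{thm:main} is such an amendment, and Theorem \ref{thm:constant} shows that none is needed for log anticanonical or nef heights. We use no result of \cite{San23} in the proofs.

Apart from tori, the closest earlier results on integral points concern vector groups with the log anticanonical height \cite{CLT12} and wonderful compactifications of adjoint groups \cite{TBT13,Cho19}. For rational points and the anticanonical height, Takloo-Bighash, Tanimoto and Tschinkel \cite{TBTT26} have recently treated solvable and semisimple groups, even when only one of the two actions extends. They point out that integral points require a separate analysis. Unlike \cite{CLT12,TBT13,Cho19} we do not consider $S$-integral points, and our method gives no explicit error term.

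\subsection{Methods}
As in the work of Eskin and McMullen \cite{EM93} and of Gorodnik, Maucourant and Oh \cite{GMO08}, we write a smoothed count as the integral of a matrix coefficient of $L^2(G(F)\backslash G(\A_F))$ over a region of bounded height. The volume of this region concentrates along dilates of finitely many polytopes, and we study the integral in boxes centred at their points. Such boxes, and averages over transverse contacts with the boundary at large primes, are also the starting point of \cite{TBTT26}.

For a general group the matrix coefficients do not decay. We therefore split the representation according to the largest normal subgroup without characters which acts trivially. In \S3 we prove a dichotomy on each piece, for each way of approaching the boundary at a large prime or at infinity: either the averages tend to zero, or they are asymptotically given by elements of a central torus. Only unitary characters of tori then survive, which is the source of the almost periodicity. Positivity comes from the fact that suitable averages converge to orthogonal projections. This is carried out in \S4. In \S5 we show that a polytope causes no oscillation if one can increase the height along it without moving in the direction of a unit, and we deduce the remaining theorems.

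\subsection{Conventions and notations}
Integral models are separated and of finite type. Heights come from continuous adelic metrics. A function on $\R$ is \emph{almost periodic} if it is a uniform limit of finite sums $\sum c_je^{it_j\tau}$ with $t_j\in\R$. It is \emph{Stepanov almost periodic} if it is such a limit for the seminorm $\sup_\tau\int_\tau^{\tau+1}|\cdot|$. We write $X_*(T)$ for the geometric cocharacter lattice of a torus. For $n\in X_*(T)_\R$ we write $\bar n$ for the average of its Galois conjugates. If $T$ is defined over $\Q$ and $n$ is fixed by complex conjugation then we call $n$ \emph{real}; it defines an element $\exp n\in T(\R)$. All objects over $\Q$ are tacitly spread out away from finitely many primes.

\section{Preliminaries}
\subsection{Reductions}\label{sec:reductions}
By the equivariant Chow lemma \cite{Sum74} and functorial resolution \cite[Ch.~3]{Kol07} there is an equivariant morphism $X'\to X$ of compactifications such that $X'$ and the reduced preimage of $D$ form a log smooth pair. The pullback of $L$ is big, and it is nef if $L$ is. The integral points are the rational points of a compact open subset of the finite adelic points of $U$, and the preimage of this subset is again compact and open.

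We then apply $\Res_{F/\Q}$. This preserves log smoothness, the data of \S\ref{sec:exponents} and the conditions of Theorem \ref{thm:constant}. The local heights above a place of $\Q$ add up to a local height on the Weil restriction.

So from now on $F=\Q$ and $(X,D)$ is log smooth. We write $\A$ for the adeles of $\Q$. We count the rational points of
\[
\Omega:=\{g\in G(\A):g_p\in W_p\text{ for all }p\},
\]
where $W=\prod_pW_p\subset U(\A_f)$ is compact and open. The height is the restriction of $H=\exp\sum_vh_v$ on $G(\A)$, where the $h_v$ are continuous Weil functions for $\sum\lambda_\alpha D_\alpha$. A prime $p$ is \emph{good} if $X$, its boundary, the action and $\omega$ have good reduction, the fields of definition of the geometric boundary components are unramified, and $W_p$ and $h_p$ are given by the model. For good $p$ we put $K_p:=G(\Z_p)$. The letter $S$ denotes a finite set of primes which contains those that are not good. We fix a right Haar measure $dg=\prod_v dg_v$ with $\vol K_p=1$ for good $p$.

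\begin{lemma}\label{lem:translate}
The difference $\log H(g_1gg_2)-\log H(g)$ is bounded for $g_1,g_2$ in a compact set, and it tends to $0$ as $g_1,g_2\to1$, in both cases uniformly in $g\in G(\A)$. One has $KWK=W$ for every small enough compact open subgroup $K\subset G(\A_f)$.
\end{lemma}
\begin{proof}
The boundary components are stable under the connected group $G\times G$. Hence $h_v(g_1gg_2)-h_v(g)$ is a Weil function for the zero divisor on $G\times X\times G$, and it extends continuously. It vanishes if $v=p$ is good and $g_1,g_2\in K_p$. Now use the compactness of $X(\Q_v)$ and of $W_p$.
\end{proof}

\subsection{Cones and polytopes}
Let $T$ be the largest torus quotient of $G$. A geometric boundary component $D'$ defines the cocharacter $m\mapsto\ord_{D'}(m)$ of $T$. For $j\in\cA_U\sqcup\cB$ let $e_j\in X_*(T)_\R$ be the average of these cocharacters over the geometric components of $D_j$. Put $e(x):=\sum_j x_je_j$ and $\bar e(x):=\overline{e(x)}$. Then $e(x)$ is real and the equations defining $C_A$ read $\bar e(x)=0$.

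\begin{lemma}\label{lem:big}
One has $\lambda(x)>0$ for all non-zero $x\in\R_{\ge0}^{\cA_U\sqcup\cB}$ with $\bar e(x)=0$.
\end{lemma}
\begin{proof}
Units on $G$ are constant multiples of characters, so $\lambda|_{\ker\bar e}$ does not depend on the boundary divisor representing $L$. As $L-\eps\sum D_\alpha$ is big for small $\eps$, it suffices to show that a prime divisor $Y$ which meets $G$ is $\Q$-linearly equivalent to an effective boundary divisor. A multiple of $Y\cap G$ is the divisor of some $f\in\Q[G]$. The right translates of $f$ span a representation of some dimension $n$, with determinant $m$. Its matrix entries are linear combinations of two-sided translates of $f$, so $\ord_{D_\alpha}(m)\ge n\ord_{D_\alpha}(f)$ for all $\alpha$. The divisor of $f^n/m$ gives the equivalence.
\end{proof}

For $x\ge0$ let $x^\flat$ be obtained by adding each $x_\beta$ with $D_\beta\not\subset D$ to the coordinate $x_\alpha$ with $D_\beta\subset D_\alpha$, and then replacing $x_\beta$ by $0$. This preserves $\lambda$ and $\bar e$, and it strictly increases $\rho$ unless $x^\flat=x$. It follows that $\rho\le a\lambda$ on $C_A$ for \emph{every} face $A$, and that equality forces $x=x^\flat$. Put
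\[
P_A:=\{x\in C_A:\lambda(x)=1,\ \rho(x)=a\},\qquad d:=\max_A\dim P_A,
\]
with $\dim\emptyset=-1$. Then $b=d$ if $a>0$, and $b=d+1$ if $a=0$.

\begin{definition}
A \emph{dominant polytope} is a non-empty polytope $P$ of dimension $d$ among the $P_{A'}$. Its \emph{support} is the set $J=E\sqcup A$ of coordinates which do not vanish on $P$, where $E\subset\cA_U$ and $A$ is a face of $D$. We write $P^\circ$ for its relative interior, $\langle P\rangle$ for its linear span, and $x=(x_E,x_A)$ for $x\in\R^J$.
\end{definition}

\begin{lemma}\label{lem:polytope}
Let $P$ be dominant. Then $\langle P\rangle=\R^J\cap\ker\bar e$, the form $\rho-a\lambda$ vanishes on this space, and $P=\{x\in\langle P\rangle:x\ge0,\ \lambda(x)=1\}$. A point of $P^\circ$ lies in no $P_{A'}\ne P$.
\end{lemma}
\begin{proof}
A point $u\in P^\circ$ has positive coordinates in $J$, so a neighbourhood of $u$ in $\R^J\cap\ker\bar e$ lies in $C_A$. The form $a\lambda-\rho$ is non-negative there and vanishes at $u$, so it vanishes identically. This gives the first sentence. The second holds because all the $P_{A'}$ are faces of the polytope $\{x\ge0,\ \bar e=0,\ \lambda=1,\ \rho=a\}$ and $P$ has maximal dimension among them.
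\end{proof}

\subsection{Measures}
For $\alpha\in\cA_U$ fix Weil functions $x_{\alpha,p}\ge0$ of $D_\alpha$, given by the model for good $p$, and put $x_\alpha:=\sum_px_{\alpha,p}$. For $\beta\in\cB$ fix a real Weil function $x_\beta\ge0$ of $D_\beta$. We take it supported so close to $D_\beta(\R)$ that $\{\beta:x_\beta(g)>0\}$ is always a face. This defines $x:\Omega\to\R_{\ge0}^{\cA_U\sqcup\cB}$. Let $\fa$ be the space of Galois invariants in $X_*(T)_\R$. Define $\ell:G(\A)\to\fa$ by $\langle m,\ell(g)\rangle=-\log|m(g)|_\A$ for characters $m$ over $\Q$. On $\Omega$ we have
\begin{equation}\label{eq:linear}
\log H(g)=\lambda(x(g))+O(1),\qquad \ell(g)=\bar e(x(g))+O(1).
\end{equation}
We equip $\Omega$ with the product measure $d\mu:=e^{-\rho(x(g))}dg=\prod_vd\mu_v$.

\subsubsection{The real place}
\begin{construction}\label{con:chart}
Let $A$ be the set of components through a point of $X(\R)$. Each $D_\beta$ has $d_\beta\in\{1,2\}$ geometric components. Choose local equations for them, real if $d_\beta=1$ and complex conjugate if $d_\beta=2$, and complete them by real functions $z$ to local coordinates. This gives a chart of $X(\R)$ with coordinates $(y_\beta)_{\beta\in A}$ and $z$, where $y_\beta$ is real or complex. Write $y_\beta=e^{-w_\beta/d_\beta}\theta_\beta$ with $|\theta_\beta|=1$, put $s=(\theta,z)$, and let $g(w,s)\in G(\R)$ be the corresponding point. As all $w_\beta\to\infty$ we have
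\[
dg_\infty=e^{\rho(w)}(\delta(s)+o(1))\,dw\,ds,\qquad h_\infty(g(w,s))=\lambda(w)+h_0(s)+o(1),
\]
locally uniformly in $s$, with $\delta>0$ and $h_0$ continuous. Also $x_\beta=w_\beta+O(1)$.
\end{construction}

\subsubsection{Finite places}
For $\alpha\in\cA_U$ let $F_\alpha$ be the field of definition of a geometric component $D'_\alpha$. A prime $\fp$ of $F_\alpha$ of degree one above a good $p$ makes $D'_\alpha$ a divisor over $\Z_p$. The index $\alpha$ is regarded as part of $\fp$. The \emph{shell} $\Sh_\fp\subset G(\Q_p)$ consists of the points which meet this divisor with multiplicity one and meet no other boundary component. A point of $W_p\cap G(\Q_p)$ is \emph{regular} if it lies in $K_p$ or in a shell.

For good $p$ the measure $\mu_p$ is uniform on residue discs and gives them all the same mass. A point over $\F_p$ on exactly one geometric component lies on a component defined over $\F_p$. So the Lang--Weil estimates give
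\begin{equation}\label{eq:shell}
\mu_\fp:=\mu_p(\Sh_\fp)=p^{-1}+O(p^{-3/2}),\qquad \mu_p(\text{irregular points})=O(p^{-2}).
\end{equation}

Given $E\subset\cA_U$ and $S$, we let $\fn=(\fn_\alpha)_{\alpha\in E}$ run over the tuples of integral ideals of the $F_\alpha$ such that $\prod_\alpha\Nm\fn_\alpha$ is squarefree and prime to $S$. Put $\mu_\fn:=\prod_{\fp\mid\fn}\mu_\fp$ and $\log\Nm\fn:=(\log\Nm\fn_\alpha)_\alpha\in\R^E$. Let $\Sh_\fn$ be the product of the $\Sh_\fp$ for $\fp\mid\fn$ and of the $K_p$ for the other $p\notin S$. Write $\zeta_E:=\prod_{\alpha\in E}\zeta_{F_\alpha}$, with Euler factors $\zeta_{E,p}$ and leading coefficient $\zeta_E^*(1)$ at $1$.

\begin{lemma}\label{lem:ideals}
Let $\chi=(\chi_\alpha)_{\alpha\in E}$ be Hecke characters, trivial on the diagonal $\R_{>0}$ and unramified outside $S$. Let $h$ be a continuous compactly supported function from $\R^E$ to a Hilbert space. Then
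\[
\sum_\fn\mu_\fn\chi(\fn)h(\log\Nm\fn-y)
\]
is bounded uniformly in $y$ and $S$. As all $y_\alpha\to\infty$ it tends to $0$ if $\chi\ne1$, and to $c_S\int h$ if $\chi=1$, where
\[
c_S:=\zeta_E^*(1)\prod_{p\in S}\zeta_{E,p}(1)^{-1}\prod_{p\notin S}\zeta_{E,p}(1)^{-1}\Big(1+\sum_{\fp\mid p}\mu_\fp\Big)>0.
\]
\end{lemma}
\begin{proof}
First consider the sum over all tuples of ideals prime to $S$, with weight $\prod\Nm\fn_\alpha^{-1}$. By Hecke's equidistribution theorem \cite[Ch.~XV]{Lan94}, the sum of $\chi_\alpha$ over the ideals of norm at most $t$ prime to $S$ is $o(t)$ if $\chi_\alpha\ne1$. If $\chi_\alpha=1$ it is asymptotic to $t$ times the residue of the partial zeta function. Partial summation and uniform approximation of $h$ prove the statement for this weight, without the product over $p\notin S$. Our weight is its Dirichlet convolution with a multiplicative function. By \eqref{eq:shell}, the absolute values of the non-constant terms in the Euler factor of that function at $p$ have sum $O(p^{-3/2})$. Dominated convergence finishes the proof.
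\end{proof}

\begin{lemma}\label{lem:cubes}
The $\mu$-measure of the preimage under $x$ of a unit cube is $O(1)$. Given $\eps>0$ and a large enough $S$, there is a compact subset of $G(\Q_S):=\prod_{p\in S}G(\Q_p)$ with the following property. In each such preimage, outside a set of measure $\eps$, the component $g_S$ lies in this compact set and $g_p$ is regular for all $p\notin S$.
\end{lemma}
\begin{proof}
The real place is handled by Construction \ref{con:chart}. Fix the components at the primes which are not good, whose measures $\mu_p$ are finite, and fix the irregular components. The remaining components contribute $O(1)$ by Lemma \ref{lem:ideals} with $E=\cA_U$. Integrating and using \eqref{eq:shell} gives the first claim. The same argument gives $O(\sum_{p\notin S}p^{-2})$ if some $g_p$ with $p\notin S$ is irregular. It gives $O(\mu_S(Y))$ if $g_S$ is confined to a set $Y$, where $\mu_S=\prod_{p\in S}\mu_p$ is a finite measure.
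\end{proof}

\begin{lemma}\label{lem:volume}
Let $\Omega_\tau$ be the set of $g\in\Omega$ for which $(\ell(g),\log H(g)-\tau)$ lies in a fixed compact set. It has finite measure, and it is empty if $\tau$ is sufficiently negative. There is an $\eta>0$ such that the following holds for $\tau\ge1$. If $d=-1$ then $\int_{\Omega_\tau}H^{-a}dg\ll e^{-\eta\tau}$. If $d\ge0$ then the integral of $H^{-a}dg$ over the part of $\Omega_\tau$ where $\dist(x(g),\bigcup_A\tau P_A)\ge R$ is $O(e^{-\eta R}\tau^d)$, uniformly in $R\ge0$.
\end{lemma}
\begin{proof}
We use Hoffman's bound \cite{Hof52}: the distance from a point to a non-empty polyhedron is at most a constant times the largest violation of the defining conditions, and the constant depends only on the linear forms involved. Let $A$ be the face on which the real part of $x=x(g)$ is supported. By \eqref{eq:linear} the point $x$ lies within $O(1)$ of $C_A$ and $\lambda(x)=\tau+O(1)$. By Lemma \ref{lem:big} this implies $\tau\ge-O(1)$ and $|x|\ll1+|\tau|$. It also implies $a\lambda(x)-\rho(x)\ge-O(1)$. If $P_A=\emptyset$ we even have $a\lambda(x)-\rho(x)\ge\eta'\tau-O(1)$ for some $\eta'>0$. Otherwise Hoffman's bound gives $a\lambda(x)-\rho(x)\ge\eta'\dist(x,\tau P_A)-O(1)$. Now $H^{-a}dg\asymp e^{\rho(x)-a\lambda(x)}d\mu$, and $O(n^{O(1)}\tau^d)$ lattice cubes lie within distance $n\ge1$ of $\tau P_A$. We conclude by Lemma \ref{lem:cubes}.
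\end{proof}

\section{Matrix coefficients}
By the product formula $dg$ descends to $[G]:=G(\Q)\backslash G(\A)$. Let $\pi$ be the unitary representation of $G(\A)$ on $\cH:=L^2([G])$ by right translation. A vector is \emph{smooth} if it is fixed by an open subgroup of $G(\A_f)$.

\subsection{Decomposition along normal subgroups}
Choose a $z$-extension \cite[\S1]{Kot82} of a Levi subgroup of $G$. It gives a central extension $1\to Q\to G^\sharp\to G\to1$, where $Q$ is a product of Weil restrictions of $\Gm$ and a Levi subgroup of $G^\sharp$ has simply connected derived group. The map $G^\sharp\to G$ is surjective on rational and on adelic points. A $Q$-torsor is a line bundle after a finite \'etale base change, and line bundles extend to a smooth compactification. So every point of $X$ has a Zariski neighbourhood $O$ such that $G^\sharp\to G$ has a section over $O\cap G$.

Let $T^\sharp$ be the largest torus quotient of $G^\sharp$ and $G':=\ker(G^\sharp\to T^\sharp)$. The kernel of $X_*(T^\sharp)_\R\to X_*(T)_\R$ is $X_*(Q)_\R$. We let $N$ run over the countably many connected normal $\Q$-subgroups of $G^\sharp$ contained in $G'$. Each is the semidirect product of a unipotent group and a direct factor of the derived Levi subgroup. In particular $(NN')(\A)=N(\A)N'(\A)$.

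Fix $N$ and put $\bG:=G^\sharp/N$. We have $H^1(\Q_p,N)=1$, and $N$ satisfies the Hasse principle \cite[Thms.~6.4, 6.6]{PR94}. Also $\bG(\Q)$ is dense in $\bG(\R)$ \cite[Thm.~7.7]{PR94}. With Lang's theorem this gives $[G^\sharp]/N(\A)=[\bG]$. The space of $N(\A)$-invariant vectors is therefore
\[
\cH^N=L^2\big(\bG(\Q)Q(\A)\backslash\bG(\A)\big),
\]
and it carries a representation of $\bG(\A)$, which we also call $\pi$.

Let $\cH_N$ be the orthogonal complement in $\cH^N$ of the spaces $\cH^{N'}$ with $N'\supsetneq N$. It is $\bG(\A)$-stable. The $\cH_N$ span $\cH$, by descending induction on $\dim N$. They are orthogonal, since the projections to $\cH^N$ and $\cH^{N'}$ commute by normality and their product is the projection to $\cH^{NN'}$. Let $Z$ be the largest central torus of $\bG$. The compact group $Z(\A)^1/Z(\Q)$ of classes of norm one acts on $\cH_N$. Splitting into its eigenspaces we obtain
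\begin{equation}\label{eq:decomposition}
\cH=\widehat{\bigoplus}_{N,\chi}\cH_{N,\chi}.
\end{equation}
The projections commute with $\pi$ and with multiplication by bounded functions of $\ell$.

We keep $N$ fixed for the rest of this section. Let $\fr$ be the Lie algebra of the unipotent radical of $\bG$, and let $\fr_1\subset\fr_2\subset\cdots$ be its upper central series. Let $V$ be the centre of the unipotent radical, which we identify with $\fr_1$. Let $G_i$ be the semisimple, $\Q$-almost simple normal subgroups of $\bG$, with Lie algebras $\fg_i$. They are simply connected. Consider
\[
\Ad_0:\bG/ZV\to\GL(\fr)\times\prod_i\GL(\fg_i).
\]
This map has finite kernel. Indeed, the identity component of its kernel in $\bG$ is normal, and its unipotent radical is $V$, which is central in it. So it is the product of $V$ and a reductive group which is normal in $\bG$. The latter contains no $G_i$, so it is a normal torus and hence central.

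\begin{lemma}\label{lem:mixing}
If $\phi\in\cH_N$ then $\langle\pi(g)\phi,\phi\rangle\to0$ as $g\to\infty$ in $G_i(\A)$.
\end{lemma}
\begin{proof}
For almost all $g_0$ the function $h\mapsto\phi(hg_0)$ lies in $L^2([G_i])$, and it has mean zero by the definition of $\cH_N$. The coefficient is the integral over $g_0$ of the matrix coefficient of this function at $g_0gg_0^{-1}$. For a simply connected, $\Q$-almost simple group the coefficients of functions of mean zero vanish at infinity, by the adelic mixing theorem \cite[Cor.~1.12]{GMO08}. Apply dominated convergence.
\end{proof}

Let $\psi$ be the standard character of $\A/\Q$. The \emph{spectral measure} $\sigma_\phi$ on $V^*(\A)$ is defined by $\langle\pi(v)\phi,\phi\rangle=\int\psi(\xi(v))\,d\sigma_\phi(\xi)$ for $v\in V(\A)$.

\begin{lemma}\label{lem:spectral}
Let $\phi\in\cH_N$.
\begin{enumerate}
\item If $0\ne Y\in V(\R)$ then $\sigma_\phi\{\xi:\xi_\infty(Y)=0\}=0$.
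\item If $\phi$ is smooth then $\sigma_\phi\{\xi:\xi_p(Y)\notin\Z_p^\times\}\to0$ as $p\to\infty$, uniformly in $Y\in V(\Z_p)\setminus pV(\Z_p)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Expand $\phi(vg)=\sum_{\xi_0\in V^*(\Q)}\phi_{\xi_0}(g)\psi(\xi_0(v))$. By Parseval's formula on $[V]$, the measure $\sigma_\phi$ is the sum over $\xi_0$ of the images of the measures $|\phi_{\xi_0}(g)|^2\beta(g)\,dg$ under $g\mapsto\xi_0\circ\Ad(g)$. Here $\beta\ge0$ is a function on $\bG(\A)$ with integral one on each coset of $\bG(\Q)Q(\A)$. The common kernel of the conjugates of $\xi_0$ is a normal $\Q$-subgroup of $\bG$. If it is non-trivial then $\phi_{\xi_0}=0$, by the definition of $\cH_N$. For all other $\xi_0$ the linear map
\[
V\to\Q[\bG],\qquad Y\mapsto\big(g\mapsto\xi_0(\Ad(g)Y)\big)
\]
is injective. A non-zero regular function vanishes on a null set of $\bG(\R)$, which proves (1).

Up to arbitrarily small mass, $\sigma_\phi$ comes from finitely many $\xi_0$ and a compact set of $g$. For large $p$ we then have $g_p\in\bG(\Z_p)$, and the above maps stay injective modulo $p$. So for these $\xi$ the proportion of $k\in\bG(\Z_p)$ with $\xi_p(\Ad(k)Y)\notin\Z_p^\times$ is $O(1/p)$, uniformly in $Y$. Since $\sigma_\phi$ is $\bG(\Z_p)$-invariant for large $p$, this proves (2).
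\end{proof}

\subsection{Finite places}
\begin{lemma}\label{lem:largep}
Let $\phi\in\cH_N$ be smooth. Then $\langle\pi(g)\phi,\phi\rangle\to0$ as $p\to\infty$, uniformly over the $g\in\bG(\A)$ for which $\Ad_0(g_p)$ or its inverse is not $p$-integral.
\end{lemma}
\begin{proof}
Let $\|\phi\|=1$, put $k(g)=\langle\pi(g)\phi,\phi\rangle$ and let $p$ be large. For a compact subgroup $C$ let $\eps(C)$ be the norm of the projection of $\phi$ to the $C$-invariant vectors. Then
\begin{equation}\label{eq:projection}
\eps(C)^2=\int_Ck(h)\,dh,\qquad |k(g)|\le\eps(C)\quad\text{if }C\subset g_p\bG(\Z_p)g_p^{-1},
\end{equation}
where $dh$ is the Haar probability measure. Since $|k(g)|=|k(g^{-1})|$, we may assume that $\Ad(g_p)$ is not integral on some $\fg_i$ or on $\fr$.

In the first case put $K_i=G_i(\Z_p)$ and $C=g_pK_ig_p^{-1}$. The element $g_p$ does not normalize $\exp(p\fg_i(\Z_p))$, which is the largest normal pro-$p$ subgroup of $K_i$. So $C\ne K_i$, and as these groups have the same volume $C\not\subset K_i$. The group $G_i(\F_p)$ is generated by unipotent elements, so $C$ is generated by pro-$p$ subgroups. Its proper open subgroups therefore have index at least $p$. Thus $\eps(C)^2\le1/p+\sup|k(h)|$, with $h$ running over $G_i(\Q_p)\setminus K_i$. This tends to zero by Lemma \ref{lem:mixing}.

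In the second case put $\Lambda=\fr(\Z_p)$, $\Lambda_j=\Lambda+\fr_j(\Q_p)$ and $\eps(Y)=\eps(\exp\Z_pY)$. Let $\eps_j$ be the supremum of $\eps(Y)$ over $Y\in\Lambda_j\setminus\Lambda$. By \eqref{eq:projection} it suffices to show that $\eps_j\to0$ for every $j$. If $j=1$ we may assume $Y\in V(\Q_p)$, as $\exp\Lambda$ fixes $\phi$ and commutes with $V$. Then $\eps(Y)^2=\sigma_\phi\{\xi:\xi_p(Y)\in\Z_p\}$, and Lemma \ref{lem:spectral}(2) applies.

Let $Y\in\Lambda_j\setminus\Lambda_1$ and $t\in\Z_p^\times$. The injection $\ad:\fr/\fr_1\to\operatorname{End}\fr$ stays injective modulo large $p$, so $\ad(tY)$ is not integral. Taking logarithms shows that $\Ad(\exp tY)$ is not integral either. It maps $\Lambda$ into $\Lambda_{j-1}$. By \eqref{eq:projection} we get $|k(\exp tY)|\le\eps_{j-1}$, and then $\eps(Y)^2\le1/p+\eps_{j-1}$. We conclude by induction on $j$.
\end{proof}

The group $\bG/Z$ is a quotient of $G$. We call $\alpha\in\cA_U$ \emph{central} if the map $G\to\bG/Z$ extends to the generic point of $D_\alpha$. Let $\Pi_\fp$ be the average of $\pi$ over $\Sh_\fp$ with respect to $\mu_p$, and put $\Pi_\fn:=\prod_{\fp\mid\fn}\Pi_\fp$. Let $\varpi_\fp$ be the idele of $F_\alpha$ which is $p$ at $\fp$ and $1$ elsewhere.

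\begin{proposition}\label{prop:finite}
Let $\phi\in\cH_N$ be smooth and let $\fp$ run over the degree one primes of $F_\alpha$.
\begin{enumerate}
\item If $\alpha$ is not central then $\langle\Pi_\fp\pi(g)\phi,\phi\rangle\to0$ as $p\to\infty$, uniformly in $g\in G(\A)$ with $g_p=1$.
\item If $\alpha$ is central then there is a homomorphism $\iota_\alpha:\Res_{F_\alpha/\Q}\Gm\to Z$, independent of $\phi$, with $\Pi_\fp\phi=\pi(\iota_\alpha(\varpi_\fp))\phi$ for almost all $\fp$. The composite map to $T$ is given by the cocharacters of the geometric components of $D_\alpha$.
\end{enumerate}
\end{proposition}
\begin{proof}
Remove the other boundary components from $D'_\alpha$ and cover the rest by finitely many affine opens $O\subset X_{F_\alpha}$. We choose them such that $O\setminus G=O\cap D'_\alpha$ is cut out by a function $t$ and $G^\sharp\to G$ has a section over $O\cap G$. The section gives a morphism $\bar g:O\cap G\to\bG$. The shell is a disjoint union of \emph{cells} $\{|t|_p=1/p\}$ of equal measure, one in each residue disc along this part of $D'_\alpha$.

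Suppose that $\Ad_0\circ\,\bar g$ does not extend to $O$. Then an entry of this matrix or of its inverse has a pole along $D'_\alpha$. That entry is non-integral on all but a proportion $O(1/p)$ of the cells. So $\alpha$ is not central, and (1) follows from Lemma \ref{lem:largep}.

Otherwise $\bar g$ extends to $O$ modulo $ZV$, since $\Ad_0$ is finite and $O$ is normal. Over the strict henselization at the generic point of $D'_\alpha$ this extension lifts to $\bG/V$. Hence there is a unique $\nu\in X_*(Z)$ such that $\bar g\,\nu(t)^{-1}$ is regular modulo $V$ at this point, and so on $O$. By uniqueness $\nu$ is defined over $F_\alpha$. The $V$-torsor $\bG\to\bG/V$ has an affine base and thus a section. We can therefore write
\[
\bar g=k\cdot\nu(t)\cdot v,\qquad k:O\to\bG,\quad v:O\cap G\to V.
\]
Here $v$ extends to $O$ if and only if $\alpha$ is central.

In the central case $\bar g\in\nu(p)\bG(\Z_p)$ on every cell of $O$. Changing $O$ or the section changes $\nu$ by a cocharacter of $Q$, and $Q(\A)$ acts trivially. So (2) holds, with $\iota_\alpha$ the composite of $\Res\nu$ and the norm.

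In the remaining case $v=t^{-n}v_0$, where $n\ge1$ and $v_0$ is regular and not identically zero on $D'_\alpha$. Outside a proportion $O(1/p)$ of the cells, $v_0$ is congruent modulo $p$ to a fixed $Y\notin pV(\Z_p)$ on the cell. Since $k\,\nu(t/p)$ fixes $\phi$ and $\nu(p)$ is central, it suffices to bound the average of $\pi(v)\phi$ over such a cell. The square of its norm is
\[
\int\big|\text{average of }\psi_p\big(t^{-n}\xi_p(v_0)\big)\big|^2\,d\sigma_\phi(\xi).
\]
The measure is supported where $\xi_p$ is integral. Suppose that $\xi_p(Y)$ is a unit and $p\nmid n$. Complete $t$ to coordinates on the disc, fix the other coordinates and write $t=pt'$. The map $t'\mapsto t'^{-n}\xi_p(v_0)$ has unit derivative and sends each unit class modulo $p$ isometrically onto a unit class. So, as for vector groups \cite{CLT12}, the average is $0$ if $n\ge2$ and $-1/(p-1)$ if $n=1$. The other $\xi$ have mass $o(1)$ by Lemma \ref{lem:spectral}(2).
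\end{proof}

\subsection{The real place}
The next lemma is an instance of the Mautner phenomenon, cf.\ \cite{HM79}.

\begin{lemma}\label{lem:mautner}
Let $\phi,\phi'\in\cH_N$. If $g_n\in\bG(\R)$ and $\Ad_0(g_n)$ leaves every compact set, then $\langle\pi(g_n)\phi,\phi'\rangle\to0$.
\end{lemma}
\begin{proof}
If $X_n\to0$ and $\Ad(g_n)X_n\to Y$, then every weak limit of $\pi(g_n)\phi$ is fixed by $\exp\R Y$, because $\pi(\exp t\Ad(g_n)X_n)\pi(g_n)\phi=\pi(g_n)\pi(\exp tX_n)\phi$. We may pass to a subsequence, and replace $g_n$ by $g_n^{-1}$ while exchanging $\phi$ and $\phi'$. So we may assume that $\Ad(g_n)$ is unbounded on $\fr$ or on some $\fg_i$, and we find such a $Y\ne0$ in that algebra. It remains to show that $\exp\R Y$ fixes no non-zero vector of $\cH_N$.

If $Y\in\fg_i$ then $\ad Y$ is nilpotent, since the eigenvalues of $\ad X_n$ tend to zero. So $\exp\R Y$ is unbounded and Lemma \ref{lem:mixing} applies. For $Y\in\fr_j(\R)$ we use induction on $j$. The case $Y\in\fr_1(\R)$ is Lemma \ref{lem:spectral}(1). Otherwise choose $X\in\fr(\R)$ with $[Y,X]\ne0$. Then $\Ad(\exp nY)X$ is a polynomial in $n$ of some degree $l\ge1$, with leading coefficient $Y'\in\fr_{j-1}(\R)$. By the first sentence, with $g_n=\exp nY$ and $X_n=X/n^l$, a vector fixed by $\exp\R Y$ is fixed by $\exp\R Y'$.
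\end{proof}

A curve $\gamma(\tau)$ in the real points of an affine variety, defined for large $\tau$, is \emph{tame} if every regular function restricts to a series $\sum_jc_je^{-\nu_j\tau}$ with real $\nu_j\to\infty$ which converges absolutely for large $\tau$. Such series may be differentiated termwise. A tame curve either converges or leaves every compact set. Let $\fz$ be the space of real elements of $X_*(Z)_\R$. We view it inside $X_*(T^\sharp)_\R$, since $Z\to T^\sharp$ has finite kernel.

\begin{proposition}\label{prop:real}
Let $\gamma$ be a tame curve in $\bG(\R)$. Define $\zeta\in X_*(T^\sharp)_\R$ by $|m(\gamma(\tau))|\asymp e^{\tau\langle m,\zeta\rangle}$ for all geometric characters $m$.
\begin{enumerate}
\item If $\gamma$ is bounded in $(\bG/Z)(\R)$, then $\zeta\in\fz$ and $\exp(-\tau\zeta)\gamma(\tau)$ converges.
\item Otherwise $\int h(t)\langle\pi(z\gamma(\tau+t))\phi,\phi'\rangle\,dt\to0$ as $\tau\to\infty$, uniformly in $z\in Z(\R)$, for all $h\in C_c(\R)$ and $\phi,\phi'\in\cH_N$.
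\end{enumerate}
\end{proposition}
\begin{proof}
If $\gamma$ is unbounded modulo $ZV$ then (2) holds by Lemma \ref{lem:mautner}. So assume that it is bounded modulo $ZV$. The real element $\zeta$ is then killed by all characters trivial on $Z$, so $\zeta\in\fz$. The tame curve $\exp(-\tau\zeta)\gamma(\tau)$ is bounded in $\bG/ZV\times T^\sharp$, over which $\bG/V$ is finite. Using a section of $\bG\to\bG/V$ we write
\[
\gamma(\tau)=\exp(\tau\zeta)\,k(\tau)\,v(\tau),
\]
where $k$ converges and $v$ is a tame curve in $V(\R)$. If $v$ converges then we are in case (1).

Otherwise we are in case (2), and $v(\tau)=e^{\nu\tau}(Y+o(1))$ with $\nu>0$ and $Y\ne0$. If $\xi_\infty(Y)\ne0$, then the first derivative of $\xi_\infty(v(\tau))$ has size $\asymp e^{\nu\tau}$ and the second is $O(e^{\nu\tau})$. Integration by parts gives $\int h(t)\psi(\xi(v(\tau+t)))\,dt\to0$ for smooth $h$, and hence for all $h\in C_c(\R)$. By Lemma \ref{lem:spectral}(1) and dominated convergence,
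\begin{equation}\label{eq:oscillation}
\Big\|\int h(t)\pi(v(\tau+t))\phi\,dt\Big\|\to0.
\end{equation}
In the integral of (2) we pair $\pi(v(\tau+t))\phi$ with the vector $\pi(\exp(t\zeta)k(\tau+t))^{-1}\phi'$, up to a unitary operator which does not depend on $t$. This vector converges, locally uniformly in $t$, to a continuous function of $t$. Approximate that function by finite sums $\sum_j h_j(t)\phi_j$ and apply \eqref{eq:oscillation}.
\end{proof}

\section{Counting}
\subsection{Set-up}
For $\Psi\in C_c(\R)$ we consider the sum
\[
\Sigma_\Psi(\tau):=\sum_{\gamma\in G(\Q)\cap\Omega}H(\gamma)^{-a}\Psi(\log H(\gamma)-\tau).
\]

\begin{definition}
Let $P$ be dominant with support $E\sqcup A$. Let $\mathcal E\subset X_*(T)_\R$ be spanned by the cocharacters of all the geometric components of the $D_\alpha$ with $\alpha\in E$. We call $P$ \emph{non-resonant} if there is an $x\in\langle P\rangle$ with $e(x)\in\mathcal E$ and $\lambda(x)\ne0$.
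\end{definition}

\begin{theorem}\label{thm:smooth}
If $d=-1$ then $G(\Q)\cap\Omega$ is finite. If $d\ge0$ then for each $\Psi\in C_c(\R)$ there is an almost periodic function $c_\Psi$ such that
\[
\Sigma_\Psi(\tau)=\tau^d\big(c_\Psi(\tau)+o(1)\big)\qquad(\tau\to\infty).
\]
It is constant if all dominant polytopes are non-resonant. If $G(\Q)\cap\Omega\ne\emptyset$ then $c_\Psi\ne0$ for some $\Psi\ge0$.
\end{theorem}

Call a function \emph{admissible} if it is the sum of an almost periodic function and a function which tends to $0$ at $+\infty$. An almost periodic $f$ satisfies $\limsup_{\tau\to\infty}|f|=\sup|f|$. So the admissible functions are closed for the seminorm $\limsup_{\tau\to\infty}|\cdot|$, as are the convergent functions. We may therefore discard errors of size $\eps\tau^d$ with $\eps$ arbitrarily small.

\subsection{Smoothing}\label{sec:smoothing}
Let $\varphi=\varphi_\infty\otimes\one_K$, where $KWK=W$ and $\varphi_\infty\in C_c(G(\R))$ is non-negative and non-zero. Put $\phi(g):=\sum_{\gamma\in G(\Q)}\varphi(\gamma g)$. For any $\phi\in\cH$ which is supported where $\ell$ is bounded, define
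\[
\Phi_\tau(g):=\one_\Omega(g)H(g)^{-a}\Psi(\log H(g)-\tau),\qquad
I_\Psi(\phi;\tau):=\int_{G(\A)}\Phi_\tau(g)\langle\pi(g)\phi,\phi\rangle\,dg.
\]
The matrix coefficient vanishes unless $\ell(g)$ is bounded, so Lemma \ref{lem:volume} applies to this integral. For the above $\phi$, unfolding gives
\[
I_\Psi(\phi;\tau)=\iint\sum_{\gamma\in G(\Q)}\Phi_\tau(g_1^{-1}\gamma g_2)\,\varphi(g_1)\varphi(g_2)\Delta(g_1)^{-1}dg_1\,dg_2,
\]
where $\Delta$ is the modular character defined by $d(g_1g)=\Delta(g_1)dg$. By Lemma \ref{lem:translate} there is a $\Psi_1\ge0$ in $C_c(\R)$ such that
\begin{equation}\label{eq:compare}
|\Sigma_\Psi(\tau)|\ll I_{\Psi_1}(\phi;\tau),\qquad |I_\Psi(\phi;\tau)|\ll\Sigma_{\Psi_1}(\tau).
\end{equation}
So $\Sigma_\Psi(\tau)$ is a finite sum, which is empty for very negative $\tau$. If $d=-1$ then $a=0$ and $\Sigma_\Psi(\tau)\to0$, which proves the first claim of Theorem \ref{thm:smooth}. From now on $d\ge0$, so that $\Sigma_\Psi(\tau)\ll\tau^d$ for $\tau\ge1$.

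Normalize $\varphi$ such that $\varphi(g_1)\varphi(g_2)\Delta(g_1)^{-1}$ has integral one. If the support of $\varphi$ is small enough then Lemma \ref{lem:translate} and the last bound give $|\Sigma_\Psi(\tau)-I_\Psi(\phi;\tau)|\le\eps\tau^d$. By \eqref{eq:decomposition} the matrix coefficient of $\phi$ is the uniformly convergent sum of those of its components. These components are smooth, and $\ell$ is uniformly bounded on their supports. Apart from the non-vanishing, Theorem \ref{thm:smooth} thus reduces to the following.

\begin{proposition}\label{prop:component}
Let $\phi\in\cH_{N,\chi}$ be smooth and supported where $\ell$ is bounded. Then $\tau^{-d}I_\Psi(\phi;\tau)$ is admissible. It converges if all dominant polytopes are non-resonant.
\end{proposition}

We prove this in the next two subsections.

\subsection{Localization}\label{sec:local}
By Lemma \ref{lem:volume} we may assume that $x(g)$ lies within a large fixed distance $R$ of $\bigcup\tau P_{A'}$. After removing $O_R(\tau^{d-1/2})$ unit cubes, there is a dominant $P$, with support $J=E\sqcup A$, such that
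\[
x_j(g)\le R\quad(j\notin J),\qquad x_j(g)\ge2\sqrt\tau\quad(j\in J).
\]
Different $P$ have different supports by Lemma \ref{lem:polytope}, so these regions are disjoint for large $\tau$.

Take $S$ so large that it contains all $p\le e^R$, and that outside $S$ the vector $\phi$ is $K_p$-invariant, $\chi$ is unramified and Proposition \ref{prop:finite}(2) holds. By Lemma \ref{lem:cubes} we may assume that $g_S$ lies in a compact set and that the components at the other primes lie in some $\Sh_\fn$, with $\fn$ indexed by $E$. The point $g_\infty$ approaches a compact subset of the real stratum on which exactly the components of $A$ meet. We cover this subset by finitely many charts as in Construction \ref{con:chart}, and insert a partition of unity and a continuous cutoff in $g_S$. The discarded sets have small mass, so the values of the cutoffs on them do not matter.

It remains to treat one chart. There $g_\infty=g(w,s)$, we put $y:=(\log\Nm\fn,w)\in\R^J$, and we impose $y_j\ge\sqrt\tau$ for all $j\in J$. By Lemma \ref{lem:polytope}, $\rho(y)-a\lambda(y)$ is a function of $\bar e(y)$. The vector $\bar e(y)$ is bounded wherever the matrix coefficient is non-zero. By Construction \ref{con:chart} the contribution of the chart is therefore
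\[
\sum_\fn\mu_\fn\iiint f\big(\bar e(y),\lambda(y)-\tau,s,g_S\big)\,\langle\Pi_\fn\pi(g(w,s)g_S)\phi,\phi\rangle\,dw\,ds\,dg_S+o(\tau^d),
\]
for some continuous $f$ of compact support.

Choose a linear projection $q$ from $\R^J$ onto $\langle P\rangle\cap\ker\lambda$, a Lebesgue measure on this $d$-dimensional space, and a continuous compactly supported function $f_0$ of integral one on it. The function $h(y,s,g_S):=f_0(q(y))f(\bar e(y),\lambda(y),s,g_S)$ has compact support, and
\[
f\big(\bar e(y),\lambda(y)-\tau,s,g_S\big)=\tau^d\int_{\langle P\rangle\cap\{\lambda=1\}}h(y-\tau u,s,g_S)\,du.
\]
So the contribution is $\tau^d\int\cJ(\tau,u)\,du+o(\tau^d)$, where $\cJ$ is supported in a fixed bounded set of $u$ and is uniformly bounded by Lemma \ref{lem:ideals}. If $u\notin P$ then $\cJ(\tau,u)=0$ for large $\tau$. If $u\in P^\circ$ then for large $\tau$ the conditions $y_j\ge\sqrt\tau$ are vacuous, and
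\begin{equation}\label{eq:J}
\begin{split}
\cJ(\tau,u)=\sum_\fn\mu_\fn\iiint &h(\log\Nm\fn-\tau u_E,r,s,g_S)\\
&\times\langle\Pi_\fn\pi(g(\tau u_A+r,s)g_S)\phi,\phi\rangle\,dr\,ds\,dg_S.
\end{split}
\end{equation}
By dominated convergence it is enough to study \eqref{eq:J} for almost every fixed $u\in P^\circ$. By uniform approximation and linearity we may assume that $h=h_1(\cdot)h_2(r,s)h_3(g_S)$.

\subsection{The limit}\label{sec:limit}
Suppose that some $\alpha\in E$ is not central. The squarefree integer $\Nm\fn_\alpha$ in \eqref{eq:J} tends to infinity with $\tau$, and so does its largest prime factor. Hence $\cJ(\tau,u)\to0$ by Proposition \ref{prop:finite}(1).

So assume that all $\alpha\in E$ are central. Put $\Theta:=\prod_{\alpha\in E}\Res_{F_\alpha/\Q}\Gm$ and $\iota:=\prod\iota_\alpha:\Theta\to Z$. Let $\chi_E$ be the character of $\Theta(\A)$ which equals $\chi\circ\iota$ on $\Theta(\A)^1$ and is trivial on $\R_{>0}^E$. We may take the chart inside a Zariski open set $O$ with a section of $G^\sharp\to G$ over $O\cap G$. This gives points $\bar g(w,s)\in\bG(\R)$ which act on $\cH_N$ as $g(w,s)$ does. We define a linear map $\zeta:\R^J\to X_*(T^\sharp)_\R$ by
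\[
\exp\zeta(y)=\iota\big((e^{-y_\alpha/[F_\alpha:\Q]})_\alpha\big)\quad(y\in\R^E),\qquad
|m(\bar g(w,s))|\asymp e^{\langle m,\zeta(w)\rangle}\quad(w\in\R^A).
\]
The second formula is meant for large $w$, and makes sense because $m\circ\bar g$ is a monomial times a unit. The map $\zeta$ lifts $-e$ and sends $\R^E$ into $\fz$. Proposition \ref{prop:finite}(2) becomes
\begin{equation}\label{eq:hecke}
\Pi_\fn\phi=\chi_E(\fn)\,\pi\big(\exp\zeta(\log\Nm\fn)\big)\phi.
\end{equation}
Apply Lemma \ref{lem:ideals} to $y\mapsto h_1(y)\pi(\exp\zeta(y))\phi$. If $\chi_E\ne1$ then $\cJ(\tau,u)\to0$. If $\chi_E=1$ then there is a $\phi'\in\cH_{N,\chi}$ such that
\[
\cJ(\tau,u)=\iint h_2(r,s)\big\langle\pi\big(\exp(\tau\zeta(u_E))\,\bar g(\tau u_A+r,s)\big)\phi',\phi\big\rangle\,dr\,ds+o(1).
\]

A regular function on $\bG$ pulls back to a convergent Laurent series with poles of finite order in the chart. As $u_A$ has positive coordinates, the curves $\tau\mapsto\bar g(\tau u_A+r,s)$ are tame. The set of $(r,s)$ for which the curve is unbounded modulo $Z$ is measurable and is stable under $r\mapsto r+tu_A$. We integrate first along these lines. Proposition \ref{prop:real}(2) and dominated convergence show that this set contributes $o(1)$.

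If $\zeta(\langle P\rangle)\not\subset\fz$, then by Proposition \ref{prop:real}(1) this accounts for all $(r,s)$, for almost every $u$. So assume that $\zeta(\langle P\rangle)\subset\fz$. For $x\in\langle P\rangle$ we have $\bar e(x)=0$. Hence $\overline{\zeta(x)}\in X_*(Q)_\R$, and its exponential acts trivially. The exponential of $\zeta(x)-\overline{\zeta(x)}$ lies in $Z(\A)^1$ and acts through $\chi$. There is thus a linear form $\vartheta:\langle P\rangle\to\R$ such that $\exp\zeta(x)$ acts on $\cH_{N,\chi}$ by $e^{i\vartheta(x)}$. Proposition \ref{prop:real}(1), applied to the remaining $(r,s)$, gives
\[
\cJ(\tau,u)=e^{i\tau\vartheta(u)}j(u)+o(1)
\]
with $j$ bounded and measurable. If $\vartheta$ is not constant on $P$, then $\int_Pe^{i\tau\vartheta(u)}j(u)\,du\to0$ by the Riemann--Lebesgue lemma. Otherwise $\vartheta=t\lambda$ for some $t\in\R$, and the integral is a multiple of $e^{it\tau}$. This proves admissibility.

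Finally let $P$ be non-resonant, with $x$ as in the definition. Then $\zeta(x)$ lies in the image of $X_*(Q\times\Theta)_\R$. Using a Galois equivariant linear section we lift $\zeta(x)-\overline{\zeta(x)}$ to a real element with average zero. The one-parameter group of this element lies in $Q(\R)\times\Theta(\A)^1$, which acts trivially as $\chi_E=1$. So $\vartheta(x)=0$, and $t=0$ since $\lambda(x)\ne0$. Proposition \ref{prop:component} follows.\qed

\subsection{Positivity}
We now prove the last claim of Theorem \ref{thm:smooth}. After translating $W$ and $H$ by a rational point we may assume that $1\in\Omega$. Fix a compact open subgroup $K=\prod_pK_p$ with $KWK=W$, so that $K\subset W$.

Let $\phi_1$ be the indicator function of the set where $\ell$ lies in a fixed ball. It has finite measure in $[G]$ by reduction theory \cite[Ch.~5]{PR94}, and $\phi_1\in\cH_{G',1}$. Let $\phi_0$ be the product of $\phi_1$ and the indicator function of $G(\Q)G(\R)K$. It is fixed by $K$ and by $G(\R)^1:=G(\R)\cap\ker\ell$. Let $\phi_{N,\chi}$ be its components. Since $\langle\phi_0,\phi_1\rangle>0$, we have $\|\phi_{G',1}\|^2=4\eta$ for some $\eta>0$. Choose finitely many components, among them $\phi_{G',1}$, such that the squared norms of the others have sum at most $\eta$. Take $S$ large enough for $K$ and for the chosen components.

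Fix a dominant $P$, a chart for its face $A$, and non-zero functions $h_1,h_2\ge0$ as in \S\ref{sec:local}. The map $\ell$ is constant on $\Sh_\fn$. Choose $g_\fn\in G(\R)$ on which $\ell$ takes the opposite value. For $u\in P^\circ$ let $\mathbb E$ denote the average over $\fn$ with weights $\mu_\fn h_1(\log\Nm\fn-\tau u_E)$. For a chosen component we claim that
\[
\mathbb E\,\langle\Pi_\fn\pi(g_\fn)\phi_{N,\chi},\phi_{N,\chi}\rangle
\]
tends to $0$ or to $\|\phi_{N,\chi}\|^2$. If some $\alpha\in E$ is not central, the limit is $0$ by Proposition \ref{prop:finite}(1). Otherwise we use \eqref{eq:hecke}. The element $\exp\zeta(\log\Nm\fn)$ lifts to $G^\sharp(\R)$, and the product of its image with $g_\fn$ lies in $G(\R)^1$. Hence $\Pi_\fn\pi(g_\fn)\phi_{N,\chi}=\chi_E(\fn)\phi_{N,\chi}$, and the claim follows from Lemma \ref{lem:ideals}. For $(G',1)$ every $\alpha$ is central and $\chi_E=1$. We deduce that
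\begin{equation}\label{eq:recurrence}
\liminf_{\tau\to\infty}\mathbb E\,\langle\Pi_\fn\pi(g_\fn)\phi_0,\phi_0\rangle\ge3\eta.
\end{equation}

Consider the elements $g$ which occur in \eqref{eq:J} for $h=h_1h_2\one_{K_S}$, where $K_S=\prod_{p\in S}K_p$. On them $\ell$ is bounded independently of $\tau$ and $u$. Choose a compact set $1\in Y_1\subset G(\R)$ such that each of them has a $g_1\in Y_1$ with $\ell(gg_1^{-1})=0$. Choose a compact $Y_2\subset G(\R)$ such that $\phi_2:=\phi_0\one_{G(\Q)Y_2K}$ satisfies $2\|\phi_0\|\,\|\phi_0-\phi_2\|\le\eta$. Let $\phi$ be as in \S\ref{sec:smoothing}, with $\varphi_\infty\ge1$ on $Y_2Y_1$. Then $\pi(g_1)\phi\ge\phi_2$ for all $g_1\in Y_1$, so
\[
\langle\pi(g)\phi,\phi\rangle\ge\langle\pi(gg_1^{-1})\phi_2,\phi_2\rangle\ge\langle\pi(gg_1^{-1})\phi_0,\phi_0\rangle-\eta.
\]
The average of $\pi(gg_1^{-1})\phi_0$ over $\Sh_\fn$ is $\Pi_\fn\pi(g_\fn)\phi_0$. So \eqref{eq:recurrence} and Lemma \ref{lem:ideals} give $\liminf_\tau\cJ(\tau,u)>0$ for every $u\in P^\circ$, where $\cJ$ is formed with this $\phi$ and $h$.

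Let $\Psi\ge0$ equal $1$ on a large enough interval, and let $P'\subset P^\circ$ be compact of positive measure. The function $\tau^d\int_{P'}h(y-\tau u,s,g_S)\,du$ is bounded, and on its support $\Phi_\tau\,dg\gg d\mu$. As the matrix coefficient of $\phi$ is non-negative, we obtain $I_\Psi(\phi;\tau)\gg\tau^d\int_{P'}\cJ(\tau,u)\,du$. This is $\gg\tau^d$ by Fatou's lemma. By \eqref{eq:compare} we get $c_{\Psi_1}\ne0$, which completes the proof of Theorem \ref{thm:smooth}.\qed

\subsection{Proof of Theorem \ref{thm:main}}\label{sec:sharp}
If $d=-1$ then $a=b=0$ and $\cN(B)$ is eventually a positive constant. So let $d\ge0$. The functional $\Psi\mapsto c_\Psi(0)$ is positive, so it is given by a Radon measure $\mathfrak m\ne0$ on $\R$. The uniqueness of $c_\Psi$ implies that $c_\Psi(\tau)=\int\Psi(t-\tau)\,d\mathfrak m(t)$. An almost periodic function is bounded and comes close to each of its values on a relatively dense set. So $\mathfrak m([\tau-R,\tau])\asymp1$ uniformly in $\tau$, for large fixed $R$.

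Let $a=0$, and take $\Psi\ge0$ of integral one. Then
\[
\cN(e^\tau)=\int_{-\infty}^\tau\Sigma_\Psi(t)\,dt+O(\tau^d)\sim\frac{c_0}{d+1}\tau^{d+1},
\]
where $c_0>0$ is the mean value of $c_\Psi$. This also proves Theorem \ref{thm:constant}(5).

Let $a>0$. Put $\Psi_0(t)=e^{at}\one_{t\le0}$, so that $e^{-a\tau}\cN(e^\tau)=\Sigma_{\Psi_0}(\tau)$, and define
\[
c(\tau):=\int\Psi_0(t-\tau)\,d\mathfrak m(t)\asymp1.
\]
For $0<\eps<1$ choose continuous functions $0\le\Psi^-\le\Psi_0\le\Psi^+\le1$ which agree outside $[-\eps,\eps]$. They decay exponentially. By the upper bounds of \S\ref{sec:smoothing}, Theorem \ref{thm:smooth} extends to them by truncation. Hence
\[
c_{\Psi^-}(\tau)-o(1)\le\frac{\cN(e^\tau)}{e^{a\tau}\tau^d}\le c_{\Psi^+}(\tau)+o(1),\qquad c_{\Psi^-}\le c\le c_{\Psi^+}.
\]
We have $c_{\Psi^\pm}\asymp1$, which gives the order of magnitude. By Fubini's theorem the integral of $c_{\Psi^+}-c_{\Psi^-}$ over any unit interval is $O(\eps)$. So $c$ is Stepanov almost periodic, and the integral of $|\cN(e^t)e^{-at}t^{-d}-c(t)|$ over $[\tau,\tau+1]$ tends to $0$. The integrand then tends to $0$ outside a set of density zero. This proves Theorem \ref{thm:main}.\qed

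If all dominant polytopes are non-resonant then $\mathfrak m$ is a multiple of the Lebesgue measure. In that case $c$ is constant and $c_{\Psi^+}-c_{\Psi^-}=O(\eps)$, so $\cN(B)\sim cB^a(\log B)^b$ with no exceptional set.

\section{The leading constant}
\subsection{Geometry}
To verify non-resonance we need to move inside the complex of faces without losing volume.

\begin{lemma}\label{lem:moving}
Let $w\in\R_{\ge0}^\cB$ be supported on a face and let $n\in X_*(T)_\R$ be real. For every $t>0$ there is a $w'\in\R_{\ge0}^\cB$, supported on a face, such that
\[
w'=w+O_n(t),\qquad e(w')=e(w)+tn,\qquad\rho(w')\ge\rho(w).
\]
\end{lemma}
\begin{proof}
Write $x_\infty=(x_\beta)_{\beta\in\cB}$. For every geometric character $m$ we have $-\log|m(g)|=\langle m,e(x_\infty(g))\rangle+O(1)$ on $G(\R)$. Choose $g_0\in G(\R)$ which maps to $\exp(-n)\in T(\R)$. As in Lemma \ref{lem:translate}, right translation by $g_0$ changes $x_\infty$ by a bounded amount. By Construction \ref{con:chart}, the set where $x_\infty=\tau w+O(1)$ has Haar measure $\gg e^{\tau\rho(w)}$, for a suitable implied constant. Its right translate by $g_0^{\lfloor t\tau\rfloor}$ has the same measure. On the translate we have $x_\infty=\tau w+O(t\tau+1)$ and $e(x_\infty)=\tau e(w)+t\tau n+O(1)$. These values of $x_\infty$ lie in $\tau^{O(1)}$ unit cubes, and the preimage of a cube at $x$ has measure $O(e^{\rho(x)})$. So the translate contains a $g_\tau$ with $\rho(x_\infty(g_\tau))\ge\tau\rho(w)-O(\log\tau)$. Let $w'$ be a limit point of $x_\infty(g_\tau)/\tau$.
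\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:constant}]
By \S\ref{sec:sharp} we may assume that $a>0$, and it suffices to show that every dominant $P$ is non-resonant. Let $u\in P^\circ$. In case (4) we have $A=\emptyset$, so $e(u)\in\mathcal E$. In case (3) the torus $T$ has the same split rank over $\Q$ and over $\R$, by the unit theorem. So every real element of $X_*(T)_\R$ is Galois invariant, and $e(u)=\bar e(u)=0$.

In the other cases apply Lemma \ref{lem:moving} with $w=u_A$, $n=-e(u)$ and $t$ small. The point $x=(u_E,w')$ satisfies $e(x)=(1-t)e(u)$, so it lies in some $C_{A'}$. Also $\rho(x)\ge a$.

In case (1) we have $\rho=\lambda$ on the cones of the faces of $D$, so $a=1$ and $\lambda(x^\flat)=\rho(x^\flat)\ge1$. The point $x^\flat/\lambda(x^\flat)$ lies in one of the $P_{A''}$ and is close to $u$. By Lemma \ref{lem:polytope} it lies in $P$. In particular the coordinates moved in forming $x^\flat$ were moved to $E$, so $e(x^\flat)-e(x)\in\mathcal E$. Thus $x^\flat-(1-t)u\in\langle P\rangle$ is mapped into $\mathcal E$ by $e$, and $\lambda$ is at least $t$ on it.

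In case (2) there is a Galois invariant convex function $\Lambda$ on $X_*(T)_\R$, the support function of $L$, with $\lambda(w)=\Lambda(e(w))$ for all $w\ge0$ supported on a face. Since $e(u_E)=-\bar e(u_A)$, we have $e(w')=(1-t)e(u_A)+t\bar e(u_A)$. So $\lambda(w')\le\lambda(u_A)$, that is $\lambda(x)\le1$. As $a\le\rho(x)\le a\lambda(x)$, equality holds throughout, and $x\in P$ by Lemma \ref{lem:polytope}. On $x-(1-t)u$ the map $e$ vanishes and $\lambda$ equals $t$.
\end{proof}

\subsection{Log anticanonical height}
In this subsection $L=-(K_X+D)$ is represented by the divisor $-\divi\omega-D$, and $a=1$. We still work over $\Q$, after Weil restriction. We make two assumptions.
\begin{enumerate}
\item[(U)] One has $\overline\Q[U]^\times=\overline\Q^\times$.
\item[(C)] If $M\ne1$ is a quotient of $G$ with $M(\R)$ compact, then $G\to M$ does not extend to $U$.
\end{enumerate}
Condition (C) is necessary for $\mathcal U(\Z)$ to be Zariski dense. It follows from (U) if $G$ has no non-trivial semisimple quotient with compact real points, for instance if $G$ is solvable. Condition (U) says that the cocharacters of the geometric components of $U\setminus G$ span $X_*(T)_\R$. It implies that $\bar e:\R^{\cA_U}\to\fa$ is surjective.

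\begin{lemma}\label{lem:full}
If $P$ is dominant then $E=\cA_U$, the face $A$ is maximal among the faces of $D$, and $b=\rk\Pic U+\#A-1$.
\end{lemma}
\begin{proof}
Let $u\in P^\circ$ and $\alpha\in\cA_U$. Apply Lemma \ref{lem:moving} with $w=u_A$ and $n=-e_\alpha$, and let $x$ be $(u_E,w')$ with $t$ added to the coordinate $\alpha$. Then $\bar e(x)=0$. As above $x^\flat\in\langle P\rangle$ for small $t$, so $\alpha\in E$. Suppose that $A\sqcup\{\beta\}$ is a face of $D$. We can then give $u$ a small positive coordinate $\beta$ and restore $\bar e=0$ by changing $u_E$. This contradicts Lemma \ref{lem:polytope}. Finally $b=\#J-\dim\fa-1$ and $\rk\Pic U=\#\cA_U-\dim\fa$.
\end{proof}

Fix a Haar measure on $\fa$. The image under $\ell$ of the measure on $[G]$ is a multiple of it, and we call the factor $\vol[G]^1$. We give $P$ the quotient of the Lebesgue measure on $\R^J$ by the surjection $(\bar e,\lambda):\R^J\to\fa\times\R$.

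Let $\mathfrak X$ be the group of continuous unitary characters of $G(\A)$ which are trivial on $G(\Q)$, on $G(\R)^\circ$, on the image of $G'(\A)$ and on almost all shells. Those trivial on a compact open subgroup $K\subset G(\A_f)$ form a group $\mathfrak X^K$, which is finite by the finiteness of class numbers. For $\chi\in\mathfrak X$ put
\begin{align*}
\hat\tau_{\mathrm{fin}}(\chi)&:=\zeta^*_{\cA_U}(1)\prod_p\zeta_{\cA_U,p}(1)^{-1}\int_{W_p\cap G(\Q_p)}\chi_p\,e^{-h_p}\,dg_p,\\
\hat\tau_A(\chi)&:=\lim_{t\to\infty}\int_{\{t\le x_\beta\le t+1\text{ for all }\beta\in A\}}\chi_\infty\,e^{-h_\infty}\,dg_\infty.
\end{align*}
The product converges absolutely by \eqref{eq:shell}. The limit exists when $A$ is a maximal face of $D$. Indeed, near the compact set $\bigcap_{\beta\in A}D_\beta(\R)$ the measure $e^{-h_\infty}dg_\infty$ is a continuous multiple of $dw\,ds$ with $w\in\R^A$, and $\chi_\infty$ is locally constant on $G(\R)$. It is a twisted mass of the residue measure of \cite{CLT10a}.

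\begin{theorem}\label{thm:peyre}
Under \textup{(U)} and \textup{(C)}, the constant in Theorem \ref{thm:constant}(1) is
\[
c=\frac1{\vol[G]^1}\lim_{K\to1}\ \sum_{P\text{ dominant}}\vol(P)\sum_{\chi\in\mathfrak X^K}\hat\tau_A(\chi)\,\hat\tau_{\mathrm{fin}}(\chi),
\]
where $A$ is the face in the support of $P$.
\end{theorem}

This has the shape of the constant conjectured in \cite[\S6.2]{San23}, with automorphic characters in place of Brauer classes. We do not carry out the comparison of the two.

\begin{proof}
We first show that only $N=G'$ contributes in \S\ref{sec:limit}. Suppose that $N$ contributes to $P$, and put $M=\bG/Z$. All $\alpha\in\cA_U$ are then central. As $M$ is affine and $U$ is normal, $G\to M$ extends to $U$. Moreover, for a set of $u$ of positive measure, the curves $g(\tau u_A+r,s)$ in some chart converge in $M(\R)$ for a set of $(r,s)$ of positive measure. Since $\langle P\rangle$ surjects onto $\R^A$, we can choose such a $u$ for which the $u_\beta$ are linearly independent over $\Q$.

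Let $Y$ be the component of $\bigcap_{\beta\in A}D_\beta$, taken as an intersection of geometric components, through the centre of the chart. Give the equations of the geometric components of $D_\beta$ the weight $u_\beta/d_\beta$. Let $f\in\Q[M]$. Each homogeneous part of negative weight in the Laurent expansion of $f$ vanishes on a set of positive measure, and so vanishes identically. In other words, the monomial valuation with these weights at the generic point of $Y$ is non-negative on $f$. By Lemma \ref{lem:full} the compact set $Y(\R)$ meets no other component of $D$. So $f$ has an expansion without terms of negative weight around each of its points. By the choice of $u$, the monomials of weight zero have absolute value one at real points. Hence there is a $C_f$ such that $\limsup|f(g_\tau)|\le C_f$ whenever $g_\tau\in G(\R)$ approaches $Y(\R)$ with $x_\beta(g_\tau)-\tau u_\beta$ bounded for all $\beta\in A$.

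This condition on $g_\tau$ is stable under right translation. If $m_0\in M(\R)$ is the limit of one of our curves, we get $|f(m_0g_0)|\le C_f$ for all $g_0\in G(\R)$ and all $f$. The image of $G(\R)$ has finite index in $M(\R)$, so $M(\R)$ is compact. By (C) we have $M=1$, that is $N=G'$.

Now let $N=G'$, so that $Z=\bG=T^\sharp$. Extend $\chi$ to $T^\sharp(\A)$, trivially on the exponentials of the Galois invariant elements of $\fz$. If $\cH_{G',\chi}\ne0$ then $\chi$ is trivial on $Q(\A)$, so it defines a character of $G(\A)$, and $\cH_{G',\chi}=\chi\cdot L^2(\fa)$. It contributes only if $\chi\circ\iota=\chi_E=1$. A Hecke character which is trivial on almost all primes of degree one is trivial, so this holds exactly when $\chi$ is trivial on almost all shells. By (U) the map $Q\times\Theta\to T^\sharp$ is surjective, so $\chi$ is then trivial on $G(\R)^\circ$. Thus we are left with the $\chi\in\mathfrak X$.

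Take $\varphi=\varphi_\infty\otimes\one_K$ normalized as in \S\ref{sec:smoothing}, with $\varphi_\infty$ supported in $G(\R)^\circ$. Only the $\chi\in\mathfrak X^K$ occur, and they are trivial on the support of $\phi$. So $\phi_{G',\chi}=\chi\phi_{G',1}$, and its matrix coefficient is $\chi(g)k_1(\ell(g))$ for a function $k_1\in C_c(\fa)$ with $\int k_1=(\int\varphi)^2/\vol[G]^1$. We absorb this coefficient into the function $f$ of \S\ref{sec:local}, and note that $\rho=\lambda$ on $\R^J$. By Lemma \ref{lem:ideals}, the limit of $\cJ(\tau,u)$ is
\[
\int\Psi\cdot\int k_1\cdot\Big(c_S\int\chi_S\,e^{-\sum_{p\in S}h_p}dg_S\Big)\cdot\int\chi_\infty\,\delta(s)e^{-h_0(s)}ds,
\]
where the last two integrals carry the cutoffs. We integrate over $P$, sum over the charts, let the cutoffs increase to one and let $S$ grow. This gives
\[
\lim_{\tau\to\infty}\tau^{-d}I_\Psi(\phi;\tau)=\frac{(\int\varphi)^2\int\Psi}{\vol[G]^1}\sum_P\vol(P)\sum_{\chi\in\mathfrak X^K}\hat\tau_A(\chi)\hat\tau_{\mathrm{fin}}(\chi).
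\]
As the support of $\varphi$ shrinks, $\int\varphi\to1$ and the left-hand side tends to $c_\Psi$. Since $a=1$ we have $c_\Psi=c\int\Psi$ by \S\ref{sec:sharp}.
\end{proof}

\subsection{Other heights}
We end with the example in which $c$ is not constant. The proof is independent of the rest of the paper.

\begin{proof}[Proof of Theorem \ref{thm:example}]
Let $X$ be the blow-up of $\mathbb P^1_x\times\mathbb P^1_y$ at $(\infty,0)$, with exceptional curve $D_0$. Let $D_1$ and $D_2$ be the strict transforms of $\{x=\infty\}$ and $\{y=0\}$. Put $D=D_0\cup D_1\cup\{y=\infty\}$, so that $U=\A^2$. The divisor $L=D_0+4D_1+5D_2$ is big, because $2L$ dominates the pullback $2D_0+D_1+D_2$ of an ample divisor.

Put $p_v=\log\max(1,|x|_v)$ and $q_v=\log\max(1,|y|_v^{-1})$. Then $q_v$ and $|p_v-q_v|$ are Weil functions for $D_0+D_2$ and $D_1+D_2$. We define a metric on $L$ by
\[
h_v=q_v+4|p_v-q_v|\quad(v\nmid\infty),\qquad h_v=q_v+4\max(0,|p_v-q_v|-1)\quad(v\mid\infty).
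\]
It is continuous, since $\min(1,|p_v-q_v|)$ extends continuously to $X(F_v)$. Write $H_0(y)=\prod_{v\mid\infty}\max(1,|y|_v)$. For non-zero $x,y\in\cO_F$ the product formula gives
\[
H(x,y)=H_0(y)\,|\Nm y|^4\prod_{v\mid\infty}e^{4\max(0,|p_v-q_v|-1)}.
\]

Let $\epsilon=1+\sqrt2$ and $y=\epsilon^{2n}$, and let $v_1,v_2$ be the real places, with $|y|_{v_1}=\epsilon^{2n}$. Every $x\in\cO_F$ with $|x|_{v_1}\le1$ and $\epsilon^{2n}\le|x|_{v_2}\le2\epsilon^{2n}$ gives a point of height exactly $\epsilon^{2n}$. Multiplication by $\epsilon^n$ turns this region into a dilate of a fixed one by the factor $\epsilon^n$, so there are $\gg\epsilon^{2n}$ such $x$. Thus $\cN$ has a jump of size $\gg B$ at each large $B=\epsilon^{2n}$. In particular $\cN(B)\gg B$ for all large $B$.

For the upper bound fix $y$ and put $R=(B/H_0(y))^{1/4}|\Nm y|^{-1}$. If $H(x,y)\le B$ then $|x|_v\le eRe^{q_v}$ at both real places. The number of non-zero integers with $|x|_{v_i}\le Y_i$ is $O(Y_1Y_2)$: there are none if $Y_1Y_2<1$, and otherwise a unit balances the two sides. So there are
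\[
\ll R^2H_0(y)=B^{1/2}H_0(y)^{1/2}|\Nm y|^{-2}
\]
choices for $x$. A principal ideal has $O(1+\log|\Nm y|)$ generators $y$ with $H_0(y)$ in a given dyadic range. Summing over the ranges below $B$, and then over the ideals, gives $\cN(B)\ll B$. So $\cN(B)/B$ is bounded and has infinitely many jumps of size $\gg1$, at points tending to infinity. It therefore has no limit.
\end{proof}

\end{document}
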